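\documentclass[oneside, reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\pf}{\noindent\textbf{Proof:\ }}
\def\cbdu{\par{\raggedleft$\Box$\par}}
\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\avg}{avg}

\begin{document}

\title[Multifractal cascade in dyadic models]{Multifractal energy cascade in dyadic models for the electron MHD and hydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the dyadic model with both Katz-Pavlovi\'c and Obukhov interactions, which arises for the electron magnetohydrodynamics and for the Navier-Stokes equation. A constant force acts on the first shell and an eddy viscosity on the last one, whose index is arbitrarily large. If the Obukhov coefficient does not exceed an explicit threshold, every solution has the Kolmogorov spectrum. Slightly above the threshold, for large shell ratio and any odd number of shells, we prove that the solution starting from rest becomes a multifractal cascade. Its dissipation rate is bounded below uniformly in the cutoff, and its energy spectrum is steeper than Kolmogorov's. Its scaling exponents of all orders are given, up to a small error, by an explicit strictly concave function, which to leading order is the log-normal law of Kolmogorov and Obukhov. In the ideal limit the refined similarity relation holds, and the energy is dissipated on a set of times of Hausdorff dimension less than one.

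\bigskip

CLASSIFICATION CODE: 35Q35, 76F02, 76W05, 34C29.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the turbulent cascade in dyadic approximations of the incompressible Hall magnetohydrodynamics (MHD) system
\begin{equation}\label{hmhd}
\begin{split}
u_t+u\cdot\nabla u-B\cdot\nabla B+\nabla p&=\nu\Delta u,\\
B_t+u\cdot\nabla B-B\cdot\nabla u+d_i\nabla\times((\nabla\times B)\times B)&=\mu\Delta B,\\
\nabla\cdot u=\nabla\cdot B&=0.
\end{split}
\end{equation}
Without the magnetic field, (\ref{hmhd}) is the Navier-Stokes equation (NSE). Below the ion inertial length $d_i$ the velocity is commonly neglected, and the second equation becomes the electron MHD (EMHD). Dai \cite{Dai} derived dyadic models for (\ref{hmhd}) and for these two limits, with an intermittency dimension $\delta\in[0,3]$ as a parameter. The NSE and EMHD models have the same nonlinearity,
\begin{equation}\label{nonlin}
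\mathcal N_j(b)=\alpha\left(\lambda_{j-1}^\theta b_{j-1}^2-\lambda_j^\theta b_jb_{j+1}\right)+\beta\left(\lambda_{j-1}^\theta b_{j-1}b_j-\lambda_j^\theta b_{j+1}^2\right),\qquad \lambda_j=\lambda^j,
\end{equation}
where $\theta=\frac{5-\delta}2$ for the NSE and $\theta=\frac{7-\delta}2$ for the EMHD. This nonlinearity goes back to Obukhov \cite{Ob} and to Desnyansky and Novikov \cite{DN}. The case $\beta=0$ is the Katz-Pavlovi\'c (KP) model \cite{KP}, and the case $\alpha=0$ is the Obukhov model.

Most rigorous work on (\ref{nonlin}) deals with finite time blow-up \cite{Ch, JL, KP, KZ} and global regularity \cite{BMR, KZ, Zh}; see also \cite{Dai, Dai2} for the coupled MHD models and \cite{CDF} for a survey. Viscous blow-up at the three dimensional scaling with $\alpha,\beta>0$ was recently announced in \cite{CDP}. The forced cascade is understood for the KP model, where the Kolmogorov state is a global attractor and dissipation persists in the inviscid limit \cite{CF, CFP}; for random forcing see \cite{FGV}. That cascade is steady, so it has no intermittency beyond what was prescribed through $\delta$.

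A central question is whether the dynamics produces intermittency on its own, and with which exponents \cite{Bif, Fri}. For (\ref{nonlin}), Bell and Nelkin \cite{BN} observed a change of spectrum at a critical value of $\beta/\alpha$. Dombre and Gilson \cite{DG} found numerically oscillations of period two in $j$, a Hopf bifurcation, and intermittent chaos. Anomalous exponents have been derived exactly by Mailybaev \cite{M1} in a shell model designed for that purpose. There are also intermittent steady solutions of models on trees \cite{AA, BM}, and perturbative calculations for stochastic shell models \cite{M3, MT}. For the classical shell models we know of no earlier proof that a cascade with constant energy flux has a non-Kolmogorov energy spectrum, and of no rigorous computation of the anomalous exponents.

We obtain both for the model (\ref{nonlin}). We drive it by a constant force and remove energy by an eddy viscosity on the $N$-th shell, and all estimates are uniform in $N$. If $\beta\le\alpha\lambda^{\theta/3}$, every solution has the Kolmogorov spectrum (Theorem \ref{thm-k41}). If $\beta$ is slightly larger, $\lambda$ is large and $N$ is odd, the solution starting from rest carries a mean energy flux of fixed size, and it violates Kolmogorov's scaling at every order except the third. We compute its exponents with an error much smaller than the anomaly (Theorem \ref{thm-main}). In the limit $N\to\infty$ we prove the refined similarity relation and determine, again up to a small error, the dimension of the dissipation measure (Theorem \ref{thm-ideal}). This holds for every $\delta$, including the value $\delta=3$ at which no intermittency is prescribed. We do not treat the vanishing limit of a linear viscosity, and we make no claim about the PDE (\ref{hmhd}).

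The mechanism is as follows. Consecutive shells form pairs. Each pair is a Toda oscillator which is driven by the preceding shell and feels all later shells as a quadratic friction. Let $v$ be the normalized ratio of two consecutive odd shells. The oscillator equation fixes the mean of $v^2$ to be $1$. Beyond the threshold, a constant energy flux requires the mean of $v^3$ to exceed $1$, so $v$ must fluctuate. We show that the friction adjusts itself from scale to scale until the fluctuation has the required size. The use of such ratios, the Kolmogorov multipliers, with an intrinsic time at each scale is taken from Mailybaev's work on hidden symmetry, and \cite{M1} is the closest predecessor of this picture. Our main tool is the classical averaging method \cite{SVM}.

\section{Structure functions: a dynamical measure of intermittency}

Denote $\Lambda=\lambda^\theta$ and $k_j=\lambda_j^\theta=\Lambda^j$. For $p>0$ and a bounded time interval $I$, the structure function of order $p$ is
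\[
S_p(j;I)=\frac1{|I|}\int_I|b_j(t)|^p\,dt.
\]
The energy flux through the $j$-th shell has the dimension of $k_jb_j^3$. Hence the theory of 1941 predicts $S_p\sim k_j^{-p/3}$. For $\delta=3$ and $p=2$, this is the $-5/3$ spectrum of hydrodynamics and the $-7/3$ spectrum of the EMHD.

A cascade is called multifractal if instead $S_p$ behaves like $k_j^{-\zeta_p}$ with $\zeta_p$ strictly concave and $\zeta_3=1$, see \cite{Fri}. In 1962, Kolmogorov \cite{K62} and Obukhov \cite{O62} made two hypotheses. In the present setting the first one, refined similarity, says that $k_j|b_j|^3$ is comparable to the dissipation rate averaged over one turnover time of the $j$-th shell. The second one is that this local average is log-normal. Together they give
\begin{equation}\label{k62}
\zeta_p=\frac p3-\frac{\mu_{\rm K}}{18}\,p(p-3)
\end{equation}
with an undetermined constant $\mu_{\rm K}>0$.

Throughout, the constants in $\lesssim$ and $\sim$ may depend on $p$ and on all coefficients of the model, but not on $N$, the shell index or time. We write $|b|$ for the $l^2$ norm and $\avg_J$ for the mean over an interval $J$.

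\section{The forced model and its reduction to a chain of oscillators}

\subsection{Forcing and eddy viscosity}
Let $\alpha,\beta,f,\sigma>0$. The ideal forced model is
\begin{equation}\label{ideal}
\frac d{dt}b_j=\mathcal N_j(b)+f\mathbf 1_{j=1},\qquad j\ge1,\qquad b_0=0.
\end{equation}
We regularize it by
\begin{equation}\label{trunc}
\frac d{dt}b_j=\mathcal N_j(b)+f\mathbf 1_{j=1}-\sigma\alpha k_{N-1}|b_N|b_N\mathbf 1_{j=N},\qquad 1\le j\le N,
\end{equation}
with $b_0=0$ and $b_j=0$ for $j>N$. Truncations with a quadratic loss at the last shell are used, for example, in \cite{CZ, M2}. The energy law
\begin{equation}\label{energy}
\frac12\frac d{dt}|b|^2=fb_1-\sigma\alpha k_{N-1}|b_N|^3
\end{equation}
shows that (\ref{trunc}) has a unique global solution for any initial data.

\begin{Definition}
A weak solution of (\ref{ideal}) is an $l^2$-valued function whose components are $C^1$ and satisfy (\ref{ideal}). For a solution of (\ref{ideal}) or (\ref{trunc}), the energy dissipated during $[t_1,t_2]$ is
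\[
\D([t_1,t_2])=\int_{t_1}^{t_2}fb_1\,dt-\frac12|b(t_2)|^2+\frac12|b(t_1)|^2.
\]
\end{Definition}

The type of cascade is decided by the number
\begin{equation}\label{kappa}
\kappa=(\alpha/\beta)^{3/2}\Lambda^{1/2},\qquad\text{and we write}\quad \eps=1-\kappa.
\end{equation}
Thus $\kappa\ge1$ if and only if $\beta\le\alpha\Lambda^{1/3}$.

\subsection{Equations for the multipliers}\label{sub-mult}
Rescaling $b$ and $t$, we may assume $\beta=f=1$. Define $\eta=(\alpha\Lambda)^{-1/2}$, $\gamma=(\alpha/\Lambda)^{1/2}$ and $Q=\Lambda^2\gamma$. Then
\begin{equation}\label{param}
\alpha=\kappa\eta,\qquad \Lambda=\kappa^{-1}\eta^{-3},\qquad \gamma=\kappa\eta^2=\kappa^{1/3}\Lambda^{-2/3},\qquad Q=\kappa^{-1}\eta^{-4}.
\end{equation}
For fixed $\kappa$, large $\Lambda$ means small $\eta$.

Let $N=2M+1$ and $Y_m=b_{2m+1}$ for $0\le m\le M$. As long as all $Y_m$ are positive, we define multipliers $u_m,v_m$ and times $s_m$, for $1\le m\le M$, by
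\[
b_{2m}=\gamma Y_{m-1}u_m,\qquad Y_m=\gamma Y_{m-1}v_m,\qquad s_m(t)=\gamma k_{2m}\int_0^tY_{m-1}\,dt'.
\]
We also set
\[
q_m=\kappa\left(u_{m+1}+\eta u_{m+1}^2\right)\quad(0\le m<M),\qquad q_M=\eta\kappa\sigma.
\]
A dot denotes $d/dt$ and a prime denotes $d/ds_m$. Substitution into (\ref{trunc}) gives
\begin{equation}\label{Y0}
\dot Y_0=1-q_0Y_0^2
\end{equation}
and
\begin{equation}\label{uv}
\begin{split}
u_m'&=1-v_m^2+\eta(1-\kappa v_m)u_m-g_mu_m,\\
v_m'&=u_mv_m+\kappa\eta u_m^2-q_mv_m^2-g_mv_m,
\end{split}
\end{equation}
where $g_m=Y_{m-1}'/Y_{m-1}$. The times satisfy $ds_1=QY_0\,dt$ and $ds_{m+1}=Qk_{2m}Y_m\,dt=Qv_m\,ds_m$. Consequently
\begin{equation}\label{g}
\begin{aligned}
g_1&=G_1-\frac{q_0}Q,& G_1&:=\frac1{QY_0^2},\\
g_{m+1}&=G_{m+1}+\frac1Q\left(\frac{u_m}{v_m}-q_m\right),\qquad& G_{m+1}&:=\frac{\kappa\eta u_m^2}{Qv_m^2}.
\end{aligned}
\end{equation}
The $m$-th pair is coupled to the larger scales only through $g_m$, and to the smaller scales only through $q_m$. The latter also determines the energy flux:
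\begin{equation}\label{flux}
\frac12\frac d{dt}\sum_{j\le2m+1}b_j^2=Y_0-\Pi_m,\qquad \Pi_m=k_{2m}q_mY_m^3,\qquad 0\le m\le M.
\end{equation}

\subsection{The limiting oscillator}\label{sub-osc}
If $\eta=g_m=q_m=0$, then (\ref{uv}) with $u_m=x$, $v_m=e^z$ is the Toda oscillator
\begin{equation}\label{toda}
x'=1-e^{2z},\qquad z'=x,
\end{equation}
with Hamiltonian
\[
H(x,z)=\tfrac12x^2+V(z),\qquad V(z)=\tfrac12\left(e^{2z}-1\right)-z.
\]
Each level set $\{H=h\}$, $h>0$, is a periodic orbit. Let $\langle\varphi\rangle_h$ be the time average of $\varphi$ over it, and define
\begin{equation}\label{Mp}
\M_p(h)=\langle e^{pz}\rangle_h=\frac{\int_{\{V<h\}}e^{pz}(h-V(z))^{-1/2}\,dz}{\int_{\{V<h\}}(h-V(z))^{-1/2}\,dz},
\end{equation}
\[
U_p(h)=\langle x^2e^{pz}\rangle_h,\qquad A_p=\frac{U_p}{U_0},\qquad \psi=\frac{1-\kappa A_{-1}}{A_1}.
\]
In this subsection the constants in $O(\cdot)$ do not depend on $\kappa$.

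\begin{Lemma}\label{le-osc}
(i) If $\varphi$ is smooth, then $\langle\varphi\rangle_h$ is smooth in $h\in[0,\infty)$. If in addition $\varphi$ and $\nabla\varphi$ vanish at the origin, there is a $C^1$ function $\chi_\varphi$ whose derivative along (\ref{toda}) is $\varphi-\langle\varphi\rangle_H$, and which satisfies $\chi_\varphi=O(H)$ and $\nabla\chi_\varphi=O(\sqrt H)$ on bounded sets.

(ii) We have $\M_2=1$ and $\M_3-\M_1=U_1$. The functions $A_p$ are smooth on $[0,\infty)$, and as $h\to0$,
\[
\M_p=1+\tfrac14p(p-2)h+O(h^2),\quad A_p=1+\tfrac18p(p-2)h+O(h^2),\quad U_p=h+O(h^2).
\]

(iii) For every $h_0>0$, we have $\inf_{h\ge h_0}A_{-1}(h)>1$.
\end{Lemma}

\pf
The map $\xi(z)=\operatorname{sgn}(z)\sqrt{2V(z)}$ is a smooth diffeomorphism of $\mathbb R$. In the coordinates $(x,\xi)=\rho(\cos\phi,\sin\phi)$ we have $H=\rho^2/2$, and (\ref{toda}) reads $\rho'=0$, $\phi'=d\xi/dz>0$. In particular the period is bounded above and below for bounded $h$. The average $\langle\varphi\rangle$ is a smooth even function of $\rho$, hence a smooth function of $h$. If $\varphi$ vanishes to second order, then
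\[
\chi_\varphi=\int_0^\phi\left(\varphi-\langle\varphi\rangle\right)(d\xi/dz)^{-1}\,d\phi
\]
is $\rho^2$ times a smooth function of $(\rho,\phi)$, periodic in $\phi$. This proves (i).

The two identities in (ii) are $\langle x'\rangle=0$ and $\langle(xe^z)'\rangle=0$. Since $V=z^2+O(z^3)$, we have $\langle x^2\rangle_h=h+O(h^2)$ and $\langle z^2\rangle_h=h/2+O(h^2)$. The expansion of $\M_p$ follows from its smoothness and from
\[
e^{pz}=1+\tfrac p2\left(e^{2z}-1\right)+\tfrac12p(p-2)z^2+O(z^3).
\]
By Green's formula, $\oint x^2e^{pz}ds=\iint_{\{H\le h\}}e^{pz}dx\,dz$. So $A_p(h)$ is the mean of $e^{pz}$ over the region $\{H\le h\}$. Equivalently, it is the mean of $\M_p$ over $[0,h]$, weighted by the period. This gives the rest of (ii), and also $A_2=1$.

Jensen's inequality now yields $A_{-1}>A_2^{-1/2}=1$ for $h>0$. For each $R$, the proportion of $\{H\le h\}$ which lies in $\{z>-R\}$ tends to zero as $h\to\infty$. Hence $A_{-1}\to\infty$, and (iii) follows.
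\cbdu

Let $\eps>0$ be small. By Lemma \ref{le-osc}, $\psi(0)=\eps$ and $\psi'(h)=-\frac38+O(h+\eps)$, and there is an absolute constant $h_0\in(0,1)$ such that
\begin{equation}\label{psi}
\psi'<-\tfrac14\ \text{ and }\ \M_3'>\tfrac12\ \text{ on }[0,h_0],\qquad \psi<0\ \text{ on }[h_0,\infty).
\end{equation}
For $0<c<\eps$ let $h(c)$ be the unique solution of $\psi(h)=c$, and for $c\ge\eps$ let $h(c)=0$. Note that $h(c)\le4\eps$. Define
\[
\Phi(c)=\kappa c\,\M_3(h(c)).
\]
We will see that a pair which feels the mean friction $q_m\approx\eta c$ settles at the level $H=h(c)$, and then exerts the mean friction $q_{m-1}\approx\eta\Phi(c)$ on the preceding pair.

\begin{Lemma}\label{le-map}
For small $\eps>0$, the equation
\begin{equation}\label{hstar}
\kappa\M_3(h_*)=1
\end{equation}
has a unique solution $h_*=\frac43\eps+O(\eps^2)$ in $[0,h_0]$. The number $c_*=\psi(h_*)=\frac12\eps+O(\eps^2)$ is a fixed point of $\Phi$ with $\Phi'(c_*)=1-\eps+O(\eps^2)$. For every $c>0$, the iterates $\Phi^n(c)$ converge to $c_*$ monotonically and exponentially fast.
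\end{Lemma}

\pf
The expansions of $h_*$ and $c_*$ follow from $\M_3=1+\frac34h+O(h^2)$ and the expansion of $\psi$. In particular $0<c_*<\eps$. The map $\Phi$ is continuous, it equals $\kappa c$ for $c\ge\eps$, and for $c<\eps$
\begin{equation}\label{dPhi}
\Phi'(c)=\kappa\M_3(h(c))+\kappa c\,\frac{\M_3'(h(c))}{\psi'(h(c))}=1+O(\eps).
\end{equation}
Thus $\Phi$ is increasing, and $\Phi'(c_*)=1-2c_*+O(\eps^2)$. By (\ref{psi}), $\Phi(c)>c$ for $c<c_*$ and $\Phi(c)<c$ for $c>c_*$. The last assertion follows.
\cbdu

\section{Kolmogorov spectrum below the threshold}

The first result requires no condition on $\Lambda$, $N$ or the initial data.

\begin{Theorem}\label{thm-k41}
Let $\Lambda>1$, $\kappa\ge1$ and $N\ge2$. Every solution of (\ref{trunc}) satisfies, for all sufficiently large $T$ and all $1\le j<N$,
\[
S_2(j;[0,T])+S_2(j+1;[0,T])\sim k_j^{-2/3},\qquad \D([0,T])\sim T.
\]
The constants do not depend on the solution.
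\end{Theorem}

\pf
As in \cite{CFP} for $\beta=0$, we pair the solution with the Kolmogorov profile. Let $X_j=k_j^{1/3}b_j$, $r=\kappa^{-2/3}\le1$ and $\mathcal L_n=\alpha^{-1}\sum_{j\le n}k_{j-1}^{-1/3}b_j$. Then $|\mathcal L_n|\lesssim|b|$, and summing (\ref{trunc}) gives
\begin{equation}\label{lin}
\dot{\mathcal L}_n=\frac f\alpha+\frac{1+r}2X_1^2+\frac{1-r}2\sum_{1\le j<n}(X_j-X_{j+1})^2-F_n,
\end{equation}
where
\[
F_n=\tfrac{1+r}2X_n^2+X_nX_{n+1}+rX_{n+1}^2\ \ (n<N),\qquad F_N=\tfrac{1+r}2X_N^2+\sigma\Lambda^{-2/3}|X_N|X_N.
\]
Take means over $[0,T]$ with $T\ge1+|b(0)|^2$, and put $A=\avg X_1^2$. By (\ref{energy}),
\[
T^{-1}|b(T)|^2+\avg|X_N|^3\lesssim1+A^{1/2}.
\]
Hence (\ref{lin}) with $n=N$ implies
\[
A+(1-r)\sum_{1\le j<N}\avg(X_j-X_{j+1})^2\lesssim1+A^{1/3}.
\]
So the left sides of the last two inequalities are $\lesssim1$, and $|\avg\dot{\mathcal L}_n|\lesssim T^{-1/2}$. Returning to (\ref{lin}), we obtain $\avg F_n\sim1$ for all $n\le N$ and large $T$. This gives $\avg|X_N|^3\sim1$, which is the claim on $\D$, and $\avg(X_n^2+X_{n+1}^2)\gtrsim1$. The matching upper bound holds because the form
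\[
F_n+\tfrac{1-r}2(X_n-X_{n+1})^2=X_n^2+rX_nX_{n+1}+\tfrac{1+r}2X_{n+1}^2
\]
is positive definite.
\cbdu

\section{Multifractal scaling beyond the threshold}

We now take $\kappa<1$ close to $1$. With $\M_p$ and $h_*$ from (\ref{Mp}) and (\ref{hstar}), define
\begin{equation}\label{zeta}
\zeta_p=\frac p3-\frac{\log\left(\kappa^{p/3}\M_p(h_*)\right)}{2\log\Lambda}.
\end{equation}
Since $z$ is not constant on $\{H=h_*\}$, H\"older's inequality shows that $\zeta_p$ is strictly concave in $p$. Moreover,
\begin{equation}\label{zeta23}
\zeta_0=0,\qquad \zeta_2=\frac23+\frac{\log(1/\kappa)}{3\log\Lambda},\qquad \zeta_3=1.
\end{equation}
The following two theorems are our main results.

\begin{Theorem}\label{thm-main}
There is $\eps_0>0$ with the following property. Fix $\kappa\in(1-\eps_0,1)$ and $\sigma>0$. There are constants $\Lambda_0$, $j_0$ and $C_p$, depending only on $\kappa,\sigma$ (and locally boundedly on $p$), such that the following holds whenever $\Lambda\ge\Lambda_0$, $f>0$ and $\alpha,\beta$ satisfy (\ref{kappa}).

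There is $T_0>0$ such that, for every odd $N\ge3$, the solution of (\ref{trunc}) with $b(0)=0$ satisfies (i)--(iii) for all $1\le j\le N-j_0$ and all bounded intervals $I\subset[T_0,\infty)$ with $|I|\ge T_0$.

(i) The energy is bounded, the dissipation is anomalous, and the third order scaling is exact:
\[
\sup_{t\ge0}|b(t)|\lesssim1,\qquad \D(I)\sim|I|,\qquad S_3(j;I)\sim k_j^{-1}.
\]

(ii) For every $p>0$, with $e_p=C_p\Lambda^{-1/5}$,
\[
k_j^{-\zeta_p-e_p}\lesssim S_p(j;I)\lesssim k_j^{-\zeta_p+e_p}.
\]

(iii) For every $p\ne3$ there is $a_p>0$, independent of $N$, $j$ and $I$, such that
\[
S_p(j;I)\lesssim k_j^{-p/3-a_p}\ \text{ if }0<p<3,\qquad S_p(j;I)\gtrsim k_j^{-p/3+a_p}\ \text{ if }p>3.
\]
\end{Theorem}

\begin{Theorem}\label{thm-ideal}
The solutions in Theorem \ref{thm-main} form a precompact family in $C([0,T];l^2)$ for every $T$. Each limit $b$ as $N\to\infty$ is a weak solution of (\ref{ideal}) with $b(0)=0$ and satisfies (i)--(iii) for all $j\ge1$. Its dissipation $\D$ is a nonnegative measure with the following properties.

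(iv) For odd $j$ and $t\ge2T_0$, let $\tau=(\beta k_{j-1}b_j(t))^{-1}$ be the turnover time. Then
\[
\frac{\D([t-\tau,t+\tau])}{2\tau}\sim k_jb_j(t)^3.
\]

(v) Let $\zeta_3'$ be the derivative of $\zeta_p$ at $p=3$ and $d=2\zeta_3'/(1-\zeta_3')$. On $[2T_0,\infty)$, the measure $\D$ is carried by a set of Hausdorff dimension at most $d+C\Lambda^{-1/10}<1$, and it vanishes on Borel sets of dimension less than $d-C\Lambda^{-1/10}$. Here $C$ depends only on $\kappa$ and $\sigma$.
\end{Theorem}

\begin{Remark}\label{rmk-k62}
Lemmas \ref{le-osc} and \ref{le-map} give, for fixed $p$,
\[
\zeta_p=\frac p3-\frac{\eps\,p(p-3)+O(\eps^2)}{6\log\Lambda},\qquad d=1-\frac{9\eps+O(\eps^2)}{4\log\Lambda}.
\]
To leading order this is the law (\ref{k62}), with $\mu_{\rm K}=3\eps/\log\Lambda$. The anomalies are of order $1/\log\Lambda$, while the errors in (ii) and (v) are negative powers of $\Lambda$. Neither $\zeta_p$ nor $d$ depends on $f$ or $\sigma$. In terms of $\lambda_j$ the exponents are $\theta\zeta_p$, so for $\delta=3$ the spectra are steeper than $-5/3$ and $-7/3$. By Theorem \ref{thm-k41}, the condition $\kappa<1$ is sharp.
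\end{Remark}

\begin{Remark}
For $p\ne3$ we locate the upper and lower scaling exponents within $e_p$ of $\zeta_p$, but we do not show that they are equal. The proof needs a large shell ratio, and it uses that the damping in (\ref{trunc}) has the same homogeneity as the nonlinearity. The case $\lambda=2$ and the case of linear viscosity remain open.
\end{Remark}

For the rest of the paper we use the normalization and notation of Subsection \ref{sub-mult}. The parameters $\kappa$ and $\sigma$ are fixed, and $\eta$ is small depending on them. The letter $C$ and the constants in $O(\cdot)$ and in the two-sided bound $\asymp$ depend only on $\kappa$ and $\sigma$, unless indicated otherwise. In particular they are independent of $\eta$ and $M$. Denote
\[
\ell=\log(1/\eta),\qquad H_m=H(u_m,\log v_m),\qquad c_m=\Phi^{M-m}(\kappa\sigma).
\]
By Lemma \ref{le-map}, $\sum_m|h(c_m)-h_*|\le C$, and there is $n_0=n_0(\kappa,\sigma)\ge1$ such that
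\begin{equation}\label{n0}
c_m<\eps\le h(c_m),\qquad \Phi'(c_m)\le1-\eps/2\qquad\text{for }m\le M-n_0.
\end{equation}

The coefficient $q_m$ oscillates rapidly with amplitude of order one, while its mean is of order $\eta$. The following definition separates the two parts.

\begin{Definition}\label{def-fr}
Let $0\le m\le M$. We say that $q_m$ has tolerance $w$ on $[0,T]$ if there are a piecewise constant function $c$ and a Lipschitz function $W$ on $[0,T]$ such that
\begin{equation}\label{fr}
k_{2m}Y_m(q_m-\eta c)=\dot W,\qquad |c-c_m|\le w,\qquad |W|\le9\ell\eta^2.
\end{equation}
\end{Definition}

Both theorems are consequences of the next lemma, which is proved in Section \ref{sec-form}.

\begin{Lemma}\label{le-cascade}
Let $b(0)=0$. Then $Y_m>0$, $|u_m|\le\ell$ and $v_m\le\ell$ for all $t>0$ and all $m$. Every $q_m$ has tolerance $\eta^{3/5}$ on every interval $[0,T]$. For $t\ge1$,
\begin{equation}\label{level}
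|H_m-h(c_m)|\le C\eta^{3/5}.
\end{equation}
If $J\subset[s_m(1),\infty)$ is an interval of the variable $s_m$ with $|J|\ge1/\eta$, then
\begin{equation}\label{mean}
\left|\avg_Jv_m^p-\M_p(h(c_m))\right|\le C_p\eta^{3/5},\qquad \left|\avg_Ju_m^2-U_0(h(c_m))\right|\le C\eta^{3/5}.
\end{equation}
\end{Lemma}

\noindent{\textbf{Proof of Theorem \ref{thm-main}:}}
Take $T_0=1/\eta$ and $j_0=2n_0$. By (\ref{Y0}) and (\ref{fr}) with $m=0$, the function $Z=Y_0e^W$ solves
\[
\dot Z=e^W-\eta ce^{-W}Z^2,\qquad Z(0)=0,\qquad c\asymp1.
\]
Therefore $Y_0\le C\eta^{-1/2}$ for all $t$, and $Y_0\asymp\eta^{-1/2}$ for $t\ge T_0$. Since
\begin{equation}\label{decay}
|b_{2m}|,\ b_{2m+1}\le(\gamma\ell)^mY_0,
\end{equation}
we have $|b|^2\le C/\eta$. Integrating (\ref{flux}) over $I$ and using $|I|\ge1/\eta$, we get
\begin{equation}\label{constflux}
\int_I\Pi_m\,dt\asymp\eta^{-1/2}|I|,\qquad 0\le m\le M.
\end{equation}
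The case $m=M$ is $\D(I)\sim|I|$.

By (\ref{level}), $H_m\le5\eps$ for $t\ge T_0$. Put $\tau_m=(k_{2m}Y_m)^{-1}$. If $\eps_0$ is small, it follows from (\ref{g}) that for $t\ge T_0$
\begin{equation}\label{late}
|u_m|\le1,\quad \tfrac12\le v_m\le2\quad(m\ge1),\qquad |\dot\tau_m|=Q|g_{m+1}|\le\tfrac12\quad(m<M).
\end{equation}
In particular, $\tau_m=\tau_{m-1}/(Qv_m)\le\tau_0\le1$ and $|\dot Y_m|\le\frac12k_{2m}Y_m^2$.

We claim that for $m<M$ and every bounded interval $I'\subset[T_0,\infty)$ with $\int_{I'}dt/\tau_m\ge1$,
\begin{equation}\label{fluxcube}
\int_{I'}\Pi_m\,dt\asymp\eta\,\mathcal J,\qquad \mathcal J:=k_{2m}\int_{I'}Y_m^3\,dt.
\end{equation}
Indeed, $\Pi_m=\eta ck_{2m}Y_m^3+Y_m^2\dot W$ by (\ref{fr}). Both the minimum and the total variation of $Y_m^2$ on $I'$ are at most $\mathcal J$. Integration by parts thus gives $|\int_{I'}Y_m^2\dot W\,dt|\le C\ell\eta^2\mathcal J$, which proves the claim. Combining (\ref{constflux}) and (\ref{fluxcube}), we obtain $S_3(j;I)\sim k_j^{-1}$ for odd $j<N$.

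Next let $p>0$ and $1\le m\le M$. The interval $I$ has $s_m$-length at least $Q$. Divide it into intervals whose $s_m$-lengths lie between $1/\eta$ and $2/\eta$. The measure $Y_{m-1}^p\,dt$ is a constant multiple of $Y_{m-1}^{p-1}\,ds_m$. By (\ref{late}), this density varies by a factor of at most $\exp(C_p\eta^3)$ on each subinterval. Since $Y_m^p=\gamma^pY_{m-1}^pv_m^p$ and $\frac12\le v_m\le2$, the first estimate in (\ref{mean}) yields
\[
\left|\log\frac{S_p(2m+1;I)}{\gamma^p\M_p(h(c_m))\,S_p(2m-1;I)}\right|\le C_p\eta^{3/5}.
\]
We sum over $m$, and use $S_p(1;I)\sim1$, $\sum_m|h(c_m)-h_*|\le C$ and
\[
\gamma^p\M_p(h_*)=\Lambda^{-2\zeta_p},\qquad \eta^{3/5}=(\kappa\Lambda)^{-1/5}.
\]
This proves (ii) for odd $j$.

If $m\le M-n_0$, then (\ref{n0}), (\ref{mean}) and $|u_m|\le1$ show that the mean of $|u_m|^p$ on each subinterval is $\sim1$. Hence $S_p(2m;I)\sim S_p(2m-1;I)$, and (i) and (ii) hold for even $j$ as well.

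Finally, let $X=k_j^{1/3}|b_j|$. By (\ref{zeta23}), $a:=\zeta_2-e_2-\frac23>0$ for large $\Lambda$. We have shown that $\avg_IX^2\lesssim k_j^{-a}$ and $\avg_IX^3\sim1$. Then (iii) follows from H\"older's inequality. For $p\le2$ we compare the order $p$ with the order $2$. For $2<p<3$ we interpolate between $2$ and $3$. For $p>3$ we interpolate the order $3$ between $2$ and $p$.
\cbdu

\noindent{\textbf{Proof of Theorem \ref{thm-ideal}:}}
By (\ref{decay}), the tails are small in $l^2$ and each $\dot b_j$ is bounded, uniformly in $N$ and $t$. The Ascoli-Arzel\`a theorem gives precompactness. The equations in integral form, the estimates (i)--(iii), the bounds (\ref{late}) and the inequality $\D\ge0$ pass to the limit.

Since the energies converge locally uniformly, it suffices to prove (iv) for finite $N$ and $j=2m+1<N$. Let $\tau=\tau_m(t)$ and $I'=[t-\tau,t+\tau]$. By (\ref{late}), $\frac12\tau\le\tau_m\le\frac32\tau$ on $I'$. So (\ref{fluxcube}) applies and gives $\int_{I'}\Pi_m\asymp\eta Y_m(t)^2$. By (\ref{flux}), this integral differs from $\D(I')$ by the increment of $\frac12\sum_{i>j}b_i^2$ over $I'$, which is at most $C\gamma^2Y_m(t)^2$ in absolute value. Hence
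\begin{equation}\label{rsh}
\D([t-\tau_m(t),t+\tau_m(t)])\asymp\eta Y_m(t)^2,
\end{equation}
which is (iv).

For (v), fix $I=[2T_0,T]$ with $T\ge3T_0$, and write $k=k_{2m}$ and $r=\Lambda^{-1/10}$. Cover $I$ by consecutive intervals of the form $[t,t+\tau_m(t)]$, on each of which $Y_m\asymp Y_m(t)$. From (\ref{rsh}), (ii) and $\zeta_{3\pm r}=1\pm r\zeta_3'+O(r^2)$ we obtain
\[
\int_I\left(k^{\zeta_3'}Y_m\right)^{\pm r}d\D\lesssim k^{1\pm r\zeta_3'}\int_{2T_0}^{T+1}Y_m^{3\pm r}\,dt\lesssim T\,k^{C_0r^2}
\]
with $C_0=C_0(\kappa,\sigma)$. By Chebyshev's inequality and the Borel-Cantelli lemma, for $\D$-almost every $t\in I$ and all large $m$,
\[
k^{-\zeta_3'-(C_0+1)r}\le Y_m(t)\le k^{-\zeta_3'+(C_0+1)r}.
\]
Recall that $\tau_m=(kY_m)^{-1}$ and $\tau_{m+1}\sim\tau_m$. By (\ref{rsh}), for such $t$ all limit points of
\[
\frac{\log\D([t-\tau,t+\tau])}{\log\tau},\qquad \tau\to0,
\]
lie in $[d-Cr,d+Cr]$. A finite measure whose local dimensions lie almost everywhere in $[d_1,d_2]$ is carried by a set of Hausdorff dimension at most $d_2$, and it vanishes on Borel sets of dimension less than $d_1$, see \cite[Chapter 10]{Fal}. Finally, $d+Cr<1$ for large $\Lambda$ by Remark \ref{rmk-k62}.
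\cbdu

\section{Formation of the cascade}\label{sec-form}

This section proves Lemma \ref{le-cascade} by a continuity argument in time. Information on $g_m$ is passed from large to small scales in Lemma \ref{le-start}. Information on $q_m$ is passed in the opposite direction in Lemmas \ref{le-capture} and \ref{le-friction}.

The continuity hypothesis on $(0,T]$ is that, for all $m$,
\begin{equation}\label{boot}
Y_m>0,\qquad |u_m|\le\ell,\qquad H_m\le\tfrac54\ell\ \text{ whenever }s_m\ge1.
\end{equation}
By the definition of $H$, and by (\ref{param}) and (\ref{g}), it implies
\begin{equation}\label{crude}
\begin{gathered}
|q_m|\le2\ell,\qquad |g_m-G_m|\le\eta^{3/2}\sqrt{G_m}+2\ell\eta^4,\\
\tfrac12\eta^{5/4}\le v_m\le\ell\ \text{ whenever }s_m\ge1.
\end{gathered}
\end{equation}
Denote $L=\eta^{-2}$. Statements about a range of $s_m$ refer to the part of this range attained for $t\le T$. All estimates are uniform in $m$, $M$ and $T$, and $o(1)$ refers to $\eta\to0$.

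\medskip

\noindent{\textbf{Proof of Lemma \ref{le-cascade}:}}
For $j\ge2$ the derivative $\dot b_j$ is quadratic in $b_{j-1},b_j,b_{j+1}$. By induction on $n$, each $b_j$ therefore vanishes at $t=0$ to order at least $\min\{n,2^j-1\}$, for every $n$. The leading terms of (\ref{trunc}) are then $\dot b_1=1$ and $\dot b_j=\alpha k_{j-1}b_{j-1}^2$, so that $b_j/t^{2^j-1}$ has a positive limit as $t\to0$. Consequently,
\begin{equation}\label{zero}
u_m,\ v_m,\ 1/G_m\ \text{ are positive for small $t>0$ and tend to $0$ as }t\to0.
\end{equation}
In particular, (\ref{boot}) holds for small $T$.

Assume (\ref{boot}) on $(0,T]$. Since $q_M=\eta c_M$, the coefficient $q_M$ has tolerance $w_M=\ell\eta$. We apply Lemma \ref{le-friction} for $m=M,M-1,\dots,1$. In each of the first $n_0$ steps we get $w_{m-1}=Cw_m$, except when $c_m=\eps$, in which case $w_{m-1}=Cw_m^{2/3}$. The exception occurs at most once. In all later steps,
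\[
w_{m-1}=(1-\eps/2)w_m+C\ell\eta.
\]
Hence $\ell\eta\le w_m\le C(\ell\eta)^{2/3}\le\eta^{3/5}$ for all $m$, which justifies each application.

Lemma \ref{le-capture} now gives $H_m\le\frac65\ell$, and so $|u_m|\le\sqrt{3\ell}$, for $s_m\ge1$. Lemma \ref{le-start} gives $|u_m|\le C$ for $s_m\le1$. The lower bounds for $Y_0$ and $v_m$ in Lemma \ref{le-start} and (\ref{crude}) prevent any $Y_m$ from reaching zero at a positive time. Thus (\ref{boot}) is strictly improved, and it holds for all $T$.

By Lemma \ref{le-start}, $s_1(1)\ge\frac12Q\eta^{1/2}\ge2L$. By the same lemma, $s_m\ge1$ implies
\[
s_{m+1}=Q\int_0^{s_m}v_m\,ds\ge C^{-1}\eta^{-3}\ge2L.
\]
So $s_m\ge2L$ for all $m$ when $t\ge1$. The estimates (\ref{level}) and (\ref{mean}) follow from Lemma \ref{le-capture}, in which $\hat w\le C(\ell\eta)^{2/3}$ at every step.
\cbdu

In the three remaining lemmas we fix $1\le m\le M$, and we write $s,u,v,q,g,G$ for $s_m,u_m,v_m,q_m,g_m,G_m$.

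\begin{Lemma}\label{le-start}
Assume (\ref{boot}). Then $Y_0\ge\min\{t/2,\eta^{1/2}\}$, and the following holds for each $m$.

(i) For $0<s\le L$ we have $\frac9{10}\le(1/G)'\le3$, and hence $\frac1{3s}\le G\le\frac{10}{9s}$. For $s\ge L$ we have $G\le2\eta^2$.

(ii) Let $S\ge1$ be fixed and $\eta$ be small depending on $S$. Then $u\asymp s$ and $v\asymp\eta s^3$ for $0<s\le S$, with constants depending on $S$.
\end{Lemma}

\pf
To obtain (i) it is enough to show that $\frac9{10}\le(1/G)'\le3$ up to a certain time, and that $G\le C\eta^{11/5}$ from that time on. Indeed, by (\ref{zero}) we have $\frac1{3s}\le G\le\frac{10}{9s}$ up to that time, so it cannot occur before $s=L$.

Whenever $Y_0\le\eta^{1/2}$, (\ref{Y0}) gives $\dot Y_0=1+O(\ell\eta)$. Thus $Y_0$ increases to $\eta^{1/2}$ and never returns below this value. During the increase, $(1/G_1)'=2\dot Y_0=2+o(1)$. Afterwards $G_1\le\eta^3$. This proves the bound on $Y_0$, and (i) for $m=1$.

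Assume (i) for some $m$. For $s\le S$, (\ref{crude}) gives $g=G(1+O(\eta))$, so $0\le g\le2/s$. As long as $0<u\le3S$ and $v\le\eta^{1/2}$, the first equation in (\ref{uv}) reads
\begin{equation}\label{ustart}
u'+gu=1+O(\eta).
\end{equation}
Hence $u'\le2$ and $(s^2u)'\ge s^2/2$, so that $s/6\le u\le2s$. In the second equation $|qv|\le1$, so
\[
\kappa\eta u^2-(1+2/s)v\le v'\le\kappa\eta u^2+(2S+1)v.
\]
This gives $v\asymp\eta s^3$. By continuity, (ii) holds.

It remains to prove (i) for $m+1$. First let $s\le\eta^{1/5}$. The quantities
\[
P=uG,\qquad R=\frac v{\kappa\eta u^3}
\]
are $\asymp1$ by (i) and (ii). From (\ref{ustart}) and (\ref{uv}),
\begin{equation}\label{logder}
u'=1-P+o(1),\qquad \frac{uv'}v=\frac1R-P+o(1).
\end{equation}
Therefore
\[
P'\le G\left(1-\tfrac{19}{10}P+o(1)\right),\qquad R'=\frac1u\left(1-(3-2P)R+o(1)\right).
\]
If $P\ge0.53$ at some time, then $P'\le-C^{-1}/s$ at that time and at all earlier times. This contradicts the boundedness of $P$ as $s\to0$. So $P<0.53$. The same argument then gives $R<0.52$. By (\ref{g}) we have $QvG_{m+1}=(Ru)^{-1}$, and (\ref{logder}) yields
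\[
\frac d{ds_{m+1}}\frac1{G_{m+1}}=2Ru\left(\frac{v'}v-\frac{u'}u\right)=2(1-R)+o(1)\in\left[\tfrac9{10},3\right].
\]
For later times we use $G_{m+1}=\kappa^2\eta^5u^2/v^2$. If $\eta^{1/5}\le s\le1$, then (ii) gives $G_{m+1}\le C\eta^3s^{-4}\le C\eta^{11/5}$. If $s\ge1$, then (\ref{crude}) gives $G_{m+1}\le4\ell^2\eta^{5/2}\le\eta^{11/5}$. This completes the induction.
\cbdu

A pair thus starts on a very large orbit of (\ref{toda}), with $H\approx\ell$. The growth of the preceding shell damps this oscillation strongly. The main point of the next lemma is that the amplitude nevertheless stays above the size of the errors, so that it can grow again to the level $h(c_m)$.

\begin{Lemma}\label{le-capture}
Assume (\ref{boot}), and let $q_m$ have tolerance $w\in[\ell\eta,\eta^{3/5}]$ on $[0,T]$. Put $\hat w=w$ if $c_m\ne\eps$, and $\hat w=w^{2/3}$ if $c_m=\eps$. Then $H_m\le\frac65\ell$ for $s\ge1$, and $|H_m-h(c_m)|\le C\hat w$ for $s\ge2L$. For smooth $\varphi$ and every interval $J\subset[2L,s_m(T)]$ with $|J|\ge1/\eta$,
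\[
\left|\avg_J\varphi(u,\log v)-\langle\varphi\rangle_{h(c_m)}\right|\le C_\varphi\hat w.
\]
\end{Lemma}

\pf
Write $\bar c=c_m$ and $\bar h=h(c_m)$. The possible values of $\bar c$ form a fixed sequence converging to $c_*\in(0,\eps)$, so all constants below can be chosen independently of $\bar c$. With $c$ and $W$ from (\ref{fr}) we have $qv=\eta cv+W'$. Set $z=\log v+W$. Then
\begin{equation}\label{z}
z'=u+D-\eta cv-g,\qquad D:=\frac{\kappa\eta u^2}v\ge0,\qquad v=e^z\left(1+O(\ell\eta^2)\right).
\end{equation}

{\it Step 1: large amplitude.}
Let $1\le s\le\eta^{-1/20}$ and $E=H(u,z)$. By (\ref{crude}) and Lemma \ref{le-start}, we have $|u|+|z|+e^z\le C\ell$, $E=H_m+o(1)$ and $\frac1{4s}\le g\le\frac3{2s}$. From (\ref{uv}) and (\ref{z}),
\begin{equation}\label{E}
E'=-gu^2+(e^{2z}-1)(D-g)+O(\ell^3\eta)\le-\frac{u^2}{4s}-D+\frac2s.
\end{equation}
Lemma \ref{le-start} (ii) gives $E(1)=\ell+O(1)$. So in this range $E\le\frac{11}{10}\ell+C$ and $\int D\,ds\le2\ell$. In particular $H_m\le\frac65\ell$.

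To see that $E$ decreases, we use the virial identity
\[
(uz)'=u^2-z(e^{2z}-1)+uD-gu(1+z)+O(\ell^3\eta).
\]
By convexity, $z(e^{2z}-1)\ge V(z)$. Hence, for $\ell^2\le S\le\frac12\eta^{-1/20}$,
\[
\int_S^{2S}E\,ds\le\frac32\int_S^{2S}u^2\,ds+C\ell^2.
\]
By (\ref{E}), $E\ge E(2S)-2$ on $[S,2S]$, and therefore
\[
E(2S)\le E(S)+2-\frac1{8S}\int_S^{2S}u^2\,ds\le E(S)+C-\frac1{12}E(2S).
\]
After $O(\log\ell)$ doublings of $S$, we find that $E\le h_+$ at some $s\le\ell^C$, for a constant $h_+\ge1$. Let $s_+$ be the first $s\ge1$ with $E=h_+$. By Lemma \ref{le-start} (ii), $s_+\to\infty$ as $\eta\to0$.

{\it Step 2: the averaged equation.}
Let $s\ge s_+$, and set
\[
\Gamma(s)=G(\min\{s,L\}),\qquad x=u-\Gamma-\eta\bar c,\qquad \mathcal E=s^{-2}+\ell\eta^2.
\]
Lemma \ref{le-start} (i), (\ref{crude}) and the inequality $\eta^{3/2}\sqrt G\le\eta^2+G^2$ give
\[
\Gamma\ge\frac1{3s},\qquad |g-\Gamma|+|\Gamma'|+(\eta+\Gamma)^2\le C\mathcal E.
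\]
As long as $H=H(x,z)\le h_++2$, equations (\ref{uv}) and (\ref{z}) become
\begin{equation}\label{xz}
\begin{split}
x'&=1-e^{2z}+\eta(1-\kappa e^z)x-\Gamma x+O(\mathcal E),\\
z'&=x+\eta\left(\kappa x^2e^{-z}-\bar c(e^z-1)\right)-\eta(c-\bar c)e^z+O(\mathcal E).
\end{split}
\end{equation}
Since $|\nabla H|\le C\sqrt H$, it follows that
\[
H'=\eta F-\Gamma x^2-\eta(c-\bar c)\left(e^{3z}-e^z\right)+O(\mathcal E\sqrt H),
\]
where $F=x^2(1-\kappa e^{-z})-\bar c(e^{2z}-1)(e^z-1)$. By Lemma \ref{le-osc} (ii),
\[
\langle F\rangle_h=U_0-\kappa U_{-1}-\bar cU_1=U_1(h)\left(\psi(h)-\bar c\right).
\]
With the correctors of Lemma \ref{le-osc} (i), define
\[
K=H-\eta\chi_F+\Gamma\chi_{x^2}=H\left(1+O(\eta+\Gamma)\right).
\]
The right sides of (\ref{xz}) and (\ref{toda}) differ by $O(\eta+\Gamma)$. So the correctors replace $F$ and $x^2$ by their averages, at the cost of an error $O(\mathcal E\sqrt H)$. Replacing $H$ by $K$ in these averages costs the same. We arrive at
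\begin{equation}\label{K}
K'=\eta U_1(K)\left(\psi(K)-\bar c\right)-\Gamma U_0(K)-\eta(c-\bar c)\left(e^{3z}-e^z\right)+O(\mathcal E\sqrt K).
\end{equation}
The last two terms are $O((s^{-2}+\eta w)\sqrt K)$.

We have $K(s_+)=h_++o(1)$. If $K=h_++1$, then (\ref{psi}) and (\ref{K}) give
\[
K'\le-C^{-1}\left(\eta+s^{-1}\right)+C\left(s^{-2}+\eta w\right)<0,
\]
because $s_+$ is large. Hence $K\le h_++1$ and (\ref{K}) hold for all $s\ge s_+$. In particular $H_m\le C$ there, and the first assertion of the lemma is proved.

{\it Step 3: the oscillation survives.}
Suppose $\bar c<\eps$. Choose a constant $h_-\in(0,\frac12)$ such that $\psi-\bar c\ge C^{-1}$ and $U_0(h)\le1.02\,h$ on $[0,h_-]$. Recall that $\Gamma\le\frac{10}{9s}$ for $s\le L$ and that $w\le\eta^{0.6}$. Then, for some constant $a>0$, the function $y=\sqrt K$ satisfies
\begin{equation}\label{y}
y'\ge\left(3a\eta-\frac{0.57}s\right)y-C\left(s^{-2}+\eta^{1.6}\right)
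\end{equation}
whenever $0<K\le h_-$ and $s_+\le s\le L$. Let $S_1=1/(a\eta)$. If $y=s^{-0.58}$ at some $s\in[s_+,S_1]$, then
\[
\left(y-s^{-0.58}\right)'\ge0.01\,s^{-1.58}-C\left(s^{-2}+\eta^{1.6}\right)>0,
\]
since $s_+$ is large and $s^{-1.58}\ge(a\eta)^{1.58}$. So $y\ge s^{-0.58}$ on $[s_+,S_1]$. For $S_1\le s\le L$ and $(a\eta)^{0.58}\le y\le\sqrt{h_-}$, (\ref{y}) gives $y'\ge a\eta y$. Thus $K\ge h_-$ for $C\ell/\eta\le s\le L$.

{\it Step 4: convergence.}
For $s\ge L$ we have $\Gamma\le2\eta^2$ and $\mathcal E\le2\ell\eta^2$. Hence (\ref{K}) implies
\[
K'=\eta U_1(K)\left(\psi(K)-\bar c\right)+O(\eta w\sqrt K).
\]
We use (\ref{psi}) and $U_1(K)\asymp K$. If $\bar c<\eps$, then $K$ stays above $h_-$, and
\[
|K-\bar h|'\le-C^{-1}\eta|K-\bar h|+C\eta w.
\]
The same inequality holds if $\bar c>\eps$, because then $\bar h=0$ and $\psi-\bar c\le\eps-\bar c<0$. If $\bar c=\eps$, then $\bar h=0$ and $K'\le-C^{-1}\eta K^2$ whenever $K\ge Cw^{2/3}$. Since $\eta L=1/\eta$, in all three cases
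\begin{equation}\label{Kh}
|K-\bar h|\le C\hat w\qquad\text{for }s\ge2L.
\end{equation}

For $s\ge L$, the pair $(x,z)$ solves (\ref{toda}) up to $O(\eta)$. During one period it therefore stays within $O(\eta)$ of an exact orbit. Divide $J$ into consecutive periods and a remainder of bounded length. As $|J|\ge1/\eta$, we obtain
\begin{equation}\label{shadow}
\left|\avg_J\varphi(x,z)-\avg_J\langle\varphi\rangle_K\right|\le C_\varphi\eta.
\end{equation}
Finally, $(u,\log v)=(x,z)+O(\eta)$ and $H_m=K+O(\eta)$. The remaining assertions follow from (\ref{Kh}) and (\ref{shadow}).
\cbdu

The last lemma shows that the error in the friction contracts from one pair to the next. This is what makes the estimates independent of the number of shells.

\begin{Lemma}\label{le-friction}
Under the assumptions of Lemma \ref{le-capture}, $q_{m-1}$ has tolerance $C\hat w$ on $[0,T]$. If $m\le M-n_0$, it has tolerance $(1-\eps/2)w+C\ell\eta$.
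\end{Lemma}

\pf
We keep the notation of the previous proof. Consider the intervals $J=[nL,(n+1)L]$, with integer $n\ge2$, which are contained in $[0,s_m(T)]$. Define
\[
\tilde c=\eta^{-1}\avg_Jq_{m-1}\ \text{ on each such }J,\qquad \tilde c=c_{m-1}\ \text{ elsewhere},
\]
and let $\tilde W=Q^{-1}\int_0^s(q_{m-1}-\eta\tilde c)\,ds$. Since $ds=Qk_{2m-2}Y_{m-1}\,dt$, the identity in (\ref{fr}) holds for $m-1$ with $\tilde c$ and $\tilde W$. The integrand is at most $3\ell$ in absolute value and has mean zero on each $J$. Hence $|\tilde W|\le9\ell L/Q\le9\ell\eta^2$. It remains to estimate $\tilde c-c_{m-1}=\tilde c-\Phi(\bar c)$ on each $J$.

For $s\ge L$ we have $g=O(\eta^2)$, so (\ref{uv}) and (\ref{z}) give the energy balance
\[
\tfrac12\left(u^2+e^{2z}\right)'=u+\eta u^2-\eta ce^{3z}+O(\ell\eta^2).
\]
Recall that $q_{m-1}=\kappa(u+\eta u^2)$ and $|J|=\eta^{-2}$. Taking the mean over $J$ and using (\ref{shadow}), we get
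\begin{equation}\label{ctilde}
\tilde c=\kappa\bar c\,\avg_J\M_3(K)+\kappa\avg_J\left((c-\bar c)e^{3z}\right)+O(\ell\eta).
\end{equation}
By (\ref{Kh}), $|\tilde c-\Phi(\bar c)|\le C\hat w$. This is the first assertion.

Now let $m\le M-n_0$. Then $\hat w=w$, and $w^2\le\eta$. Linearizing (\ref{K}) at $\bar h$ and taking the mean over $J$ gives
\[
U_1(\bar h)\psi'(\bar h)\avg_J(K-\bar h)=\avg_J\left((c-\bar c)\left(e^{3z}-e^z\right)\right)+O(\ell\eta).
\]
We linearize $\M_3(K)$ in (\ref{ctilde}) and insert this relation. The result is
\[
\tilde c-\Phi(\bar c)=\avg_J\left((c-\bar c)\,\mathcal R(z)\right)+O(\ell\eta),
\]
where
\[
\mathcal R(z)=\kappa e^{3z}+\frac{\kappa\bar c\,\M_3'(\bar h)}{U_1(\bar h)\psi'(\bar h)}\left(e^{3z}-e^z\right).
\]
By (\ref{n0}), $\bar c<\eps\le\bar h\le4\eps$. So the fraction is bounded by an absolute constant, and $|z|$ is at most an absolute multiple of $\sqrt\eps$ on $J$. If $\eps_0$ is small, it follows that $\mathcal R(z)>0$ on $J$. Moreover, the identity $\M_3-\M_1=U_1$ and (\ref{dPhi}) show that $\langle\mathcal R\rangle_{\bar h}=\Phi'(\bar c)$. Using (\ref{Kh}), (\ref{shadow}) and (\ref{n0}), we conclude that
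\[
|\tilde c-\Phi(\bar c)|\le w\avg_J\mathcal R(z)+C\ell\eta\le(1-\eps/2)w+C\ell\eta.
\]
\cbdu

\end{document}
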